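\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\lie}[1]{\mathfrak{#1}}
\newcommand{\lr}[1]{\left\langle #1\right\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\co}{\colon}
\newcommand{\tM}{\widetilde M}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Cas}{Cas}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{problem}{Problem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}

\begin{document}

\title[Submersions onto Spaces of Higher Rank]{Riemannian Submersions onto Homogeneous Spaces of Higher Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Grove asked for the classification of Riemannian submersions from compact Lie groups with bi-invariant metrics. We give it, for every compact group and with no assumption on the fibers, when the base is a symmetric space without rank one factors, or a normal homogeneous space $G/H$, $G$ simple, that fibers over one. Such submersions are built from multiplication maps. We also prove that the action of $G$ lifts to every closed non-negatively curved manifold that submerses onto such a base.
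\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

In which ways can a given geometric space arise as the quotient of another one? Consider a compact Lie group $G$ with a bi-invariant metric $Q$, and a closed subgroup $H$. The normal homogeneous space $G/H$ is a quotient of $G$. It is also a quotient of every power of $G$, through the \emph{multiplication map}
\begin{equation}\label{eq:mult}
G^n\to G/H,\qquad (x_1,\dots,x_n)\mapsto x_1x_2\cdots x_nH.
\end{equation}
If the $j$-th factor carries the metric $w_jQ$ and $\sum w_j^{-1}=1$, then \eqref{eq:mult} is a Riemannian submersion. Its fibers are the orbits of $G^{n-1}\times H$, acting by left and right translations. In general they are not totally geodesic.

Riemannian submersions preserve non-negative sectional curvature, and quotients of Lie groups are a basic source of manifolds with this property. This motivates the following problem \cite[Problem 5.4]{grove}.

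\begin{problem}[Grove]\label{prob:grove}
Classify the Riemannian submersions whose total space is a compact Lie group with a bi-invariant metric.
\end{problem}

Ranjan \cite{ranjan} asked whether totally geodesic fibers must be cosets. Building on Munteanu--Tapp \cite{mt}, Speran\c ca \cite{speranca} proved this for all compact groups, simple or not. Without that assumption, the submersion is known to be algebraic (Lin--Mendes--Radeschi \cite{lmr}), but it need not come from a group action: Kerin--Shankar \cite{ks} found counterexamples such as $SO(16)\to S^{15}\to S^8$. For the analogous problem on spheres and projective spaces, see \cite{gg,lw,rsw}.

Here we impose no condition on the group or on the fibers, and prescribe the base instead. Let $G$ be a simply connected compact semisimple Lie group and $K$ the fixed group of an involution $\sigma$. We call $(G,K)$ a \emph{higher rank pair} if $G$ acts almost effectively on $G/K$ and every irreducible factor of $G/K$ has rank at least two.

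\begin{theorem}\label{thm:main}
Let $(G,K)$ be a higher rank pair with $G$ simple, let $H\subseteq K$ be a closed subgroup, and give $G/H$ a normal metric. Let $\pi\co M\to G/H$ be a Riemannian submersion from a compact connected Lie group with a bi-invariant metric. Then a finite cover of $M$ is isometric to a product $G^n\times M'$ of Lie groups with bi-invariant metrics, in such a way that
\[\pi(x_1,\dots,x_n,z)=x_1x_2\cdots x_nH.\]
The fibers of $\pi$ are the orbits of a group of left and right translations of $M$.
\end{theorem}

Every simple $G$ has a symmetric quotient $G/K$ of the same rank as $G$. Taking $H=K$ or $H=\{1\}$, Theorem \ref{thm:main} therefore covers all simply connected irreducible compact symmetric spaces of rank at least two, including the Lie groups. It also covers the flag manifolds $G/T$ with $G\neq SU(2),SU(3)$, and the real, complex and quaternionic Stiefel manifolds of $k\geq2$ frames in dimension at least five. Moreover, such a base splits off wherever it appears as a factor.

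\begin{cor}\label{cor:product}
Let $G/H$ and $M$ be as in Theorem \ref{thm:main} and let $B'$ be any Riemannian manifold. Up to a finite cover and an isometry, every Riemannian submersion $M\to G/H\times B'$ is the product of a multiplication map and a Riemannian submersion $M'\to B'$.

In particular, if the base is a simply connected compact symmetric space without rank one factors, then the submersion is a projection followed by a product of multiplication maps.
\end{cor}

Part of this rigidity holds for an arbitrary total space of non-negative curvature. Write $\lie g=\lie k\oplus\lie p$ for the eigenspace decomposition of $\sigma$. Call a $G$-invariant metric on $G/H$ \emph{adapted} if $G/H\to G/K$ is a Riemannian submersion with horizontal space $\lie p$ at the base point. Normal metrics are adapted.

\begin{theorem}\label{thm:lift}
Let $(G,K)$ be a higher rank pair, let $H\subseteq K$ be a closed subgroup, and give $G/H$ an adapted metric. Let $\pi\co M\to G/H$ be a Riemannian submersion from a closed connected manifold of non-negative sectional curvature, with fiber $F$. Then $G$ acts smoothly on $M$ so that $\pi$ is equivariant, that is,
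\[M\cong G\times_HF\]
as a bundle. If $H=K$, the holonomy group of $\pi$ is contained in a finite dimensional Lie group acting smoothly on $F$.
\end{theorem}

For instance, if a closed non-negatively curved manifold submerses onto a simply connected simple Lie group of rank at least two with a bi-invariant metric, then the bundle is trivial. The structure group is a priori $\mathrm{Diff}(F)$, and every fiber bundle occurs if the curvature assumption is dropped. We do not claim that the lifted action is isometric.

The rank hypothesis in Theorem \ref{thm:main} is necessary, as the Kerin--Shankar submersion onto $S^8$ shows. We do not solve Problem \ref{prob:grove} in full: nothing is said here about bases of rank one, or about general biquotients.

Our starting point is that, in non-negative curvature, the horizontal distribution is integrable over each flat of the base. Observations of this kind were used for vector bundles over flat manifolds by \"Ozaydin--Walschap \cite{ow} and over products (see \cite[Corollary 3.8]{wsurvey}). Under the stronger hypothesis of parallel curvature, vector bundles over symmetric spaces were shown to be homogeneous by Guijarro--Sadun--Walschap \cite{gsw}. We read integrability over flats as a set of relations among the horizontal lifts. In higher rank, these turn out to be the defining relations of a twisted current algebra.

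\subsection{Preliminaries and description of each step}\label{sec:prelim}

All submersions are smooth, and \cite{gw} is our general reference. The horizontal lifts of a curve in the base define a \emph{holonomy transformation} between the fibers over its endpoints. The differentials of these maps along a horizontal geodesic give the \emph{holonomy fields}. The \emph{dual leaf} through a point consists of the points joined to it by horizontal curves, or equivalently by broken horizontal geodesics \cite[Section 2]{wdual}.

Fix a higher rank pair $(G,K)$. The group $K$ is connected and $B=G/K$ is simply connected. Let $\pi\co M\to B$ be a Riemannian submersion with $M$ closed, connected and non-negatively curved. Consider
\[\tM=\{(x,g)\in M\times G~|~\pi(x)=gK\}.\]
The right action $R_k(x,g)=(x,gk)$ of $K$ is free, with quotient $M$. Denote by $A^*$ the action field of $A\in\lie k$. For $X\in\lie p$, let $X^*$ be the field on $\tM$ whose $G$-component is the left invariant field $X$, and whose $M$-component $\bar X$ is the horizontal lift of $g_*X\in T_{gK}B$. Then
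\begin{equation}\label{eq:equiv}
[A^*,U^*]=[A,U]^*\qquad\text{for } A\in\lie k,\ U\in\lie g.
\end{equation}

The fields $U^*$ are the horizontal lifts of the left invariant fields for the pulled back connection on $\tM\to G$. Hence $[X^*,Y^*]-[X,Y]^*=(2\mathcal A_{\bar X}\bar Y,0)$, where $\mathcal A$ is the integrability tensor of $\pi$. If $X,Y\in\lie p$ commute, O'Neill's formula gives
\[0=\lr{R^M(\bar X,\bar Y)\bar Y,\bar X}+3\|\mathcal A_{\bar X}\bar Y\|^2,\]
and both terms vanish. In particular,
\begin{equation}\label{eq:flat}
[X^*,Y^*]=0\qquad\text{whenever } X,Y\in\lie p \text{ and } [X,Y]=0.
\end{equation}

Define the \emph{twisted current algebra} and its positive part by
\[\lie P=\lie k\oplus s\lie p\oplus s^2\lie k\oplus s^3\lie p\oplus\cdots\subseteq\lie g\otimes\R[s],\qquad \lie n=s\lie p\oplus s^2\lie k\oplus\cdots.\]
The algebra $\lie n$ is generated by $s\lie p$. The algebra $\lie P$ is a module over $\mathcal R=\R[s^2]$, and its bracket is $\mathcal R$-bilinear. The algebraic step of the paper is the following presentation.

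\begin{theorem}\label{thm:pres}
Let $\lie L$ be a real Lie algebra and $\varphi\co\lie g\to\lie L$ a linear map such that
\begin{enumerate}[$(a)$]
\item $[\varphi(A),\varphi(U)]=\varphi([A,U])$ for all $A\in\lie k$ and $U\in\lie g$;
\item $[\varphi(X),\varphi(Y)]=0$ for all commuting $X,Y\in\lie p$.
\end{enumerate}
Then there is a unique homomorphism $\Phi\co\lie P\to\lie L$ with $\Phi(A)=\varphi(A)$ for $A\in\lie k$ and $\Phi(sX)=\varphi(X)$ for $X\in\lie p$.
\end{theorem}

By \eqref{eq:equiv} and \eqref{eq:flat}, we obtain a homomorphism $\Phi$ from $\lie P$ to the vector fields on $\tM$. The field $\Phi(U)$ projects to the left invariant field $U(1)$ on $G$, since this holds on generators. The geometric step is a finiteness theorem of Ambrose--Singer type.

\begin{theorem}\label{thm:finite}
There is a nonzero $f\in\mathcal R$ with $\Phi(f\lie P)=0$. In particular, the fields $U^*$ generate a finite dimensional Lie algebra.
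\end{theorem}

Its proof relies on Wilking's work on dual leaves.

\begin{theorem}[Wilking \cite{wdual}, Theorems 2, 3 and Section 3]\label{thm:wilking}
The dual leaves of a Riemannian submersion from a closed non-negatively curved manifold form a singular Riemannian foliation. Along a horizontal geodesic, the normal space of the dual leaf is spanned by parallel Jacobi fields that arise from variations by horizontal geodesics.
\end{theorem}

Theorem \ref{thm:lift} follows from Theorem \ref{thm:finite} by splitting off the part of $\lie P/f\lie P$ supported at $s^2=1$. When $M$ is a Lie group, we show that $\Phi$ factors through evaluation at finitely many real points. These points become the vertices of a graph whose edges are the simple factors of $M$, and the multiplication map is read off a path in this graph. As in \cite{speranca}, we first reduce to a single dual leaf by the next result.

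\begin{theorem}[Lytchak \cite{lytchak}, Corollary 3.3]\label{thm:lytchak}
Let $\mathcal F$ be a regular Riemannian foliation of a simply connected compact symmetric space. Then the space is a Riemannian product $M_1\times M_2$, the dual leaves are the slices $M_1\times\{z\}$, and every leaf of $\mathcal F$ is the product of a submanifold of $M_1$ with $M_2$.
\end{theorem}

Section \ref{sec:pres} proves Theorem \ref{thm:pres}. Section \ref{sec:AS} contains the proofs of Theorems \ref{thm:finite} and \ref{thm:lift}. Theorem \ref{thm:main} and Corollary \ref{cor:product} are proved in section \ref{sec:groups}.

\section{The twisted current algebra}\label{sec:pres}

If $G/K$ is reducible, $\lie P$ is the direct sum of the algebras of its factors. By $(a)$ and $(b)$, the images under $\varphi$ of different factors commute. It is thus enough to prove Theorem \ref{thm:pres} for irreducible $G/K$, which we assume until section \ref{sec:ideals}. We let $\lr{\,,}$ be the negative of the Killing form of $\lie g$ and regard $\lie k$ as a subalgebra of $\lie{so}(\lie p)$.

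\subsection{Relations of degree two}

For Lie groups, the next lemma goes back to Kostant \cite{kostant}.

\begin{lem}\label{lem:simons}
If $D\in\lie{so}(\lie p)$ satisfies $\lr{DX,Y}=0$ for all commuting $X,Y\in\lie p$, then $D\in\lie k$. Consequently, the kernel of the bracket $\Lambda^2\lie p\to\lie k$ is spanned by the elements $X\wedge Y$ with $[X,Y]=0$.
\end{lem}
\begin{proof}
The normal space of the $K$-orbit through $X$ is the centralizer of $X$ in $\lie p$. So $D$ is tangent to all $K$-orbits. It therefore lies in the Lie algebra of $K'$, the identity component of the group of orthogonal maps that preserve each orbit. The compact group $K'$ acts irreducibly, and it is not transitive on the unit sphere because the rank is at least two. The curvature tensor of $G/K$ takes values in its Lie algebra.

Simons' theorem \cite{simons} states that an irreducible, non-transitive holonomy system is symmetric. That is, $K'$ preserves the curvature tensor. Hence $D$ is in the isotropy algebra of the isometry group of $G/K$, which is $\lie k$. It follows that a $2$-form vanishing on all commuting pairs has the form $\lr{A,[X,Y]}$ with $A\in\lie k$. This gives the second statement.
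\end{proof}

\subsection{Relations of higher degree}

Fix a maximal torus of $\lie k$ and let $(\,,)$ be the inner product that $\lr{\,,}$ induces on weights.

\begin{lem}\label{lem:index}
Let $\theta$ be a root of $\lie k$. Put $n_\mu=2(\mu,\theta)/(\theta,\theta)$, where $\mu$ runs over the weights of $\lie p^\C$ with multiplicity, and let $n=\max n_\mu$. Then $n\geq1$ and $\sum n_\mu^2>4n$.
\end{lem}
\begin{proof}
The subalgebra $\lie{su}(2)\subseteq\lie k$ of $\theta$ acts non-trivially on $\lie p$, so $n\geq1$. An irreducible summand of $\lie p^\C$ of dimension $j+1$ contributes $j(j+1)(j+2)/3$ to the sum, and those with $j$ odd come in pairs. So the inequality can fail in two cases only: the non-trivial part $E\subseteq\lie p$ of the representation is the standard $\R^4$ or the standard $\R^3$.

In both cases $SU(2)$ is transitive on the spheres of $E$. Let $X,Y\in\lie p$ commute and let $X_E,Y_E$ be their components in $E$. For $A\in\lie{su}(2)$ we have $\lr{[A,X_E],Y_E}=\lr{A,[X,Y]}=0$, so $X_E$ and $Y_E$ are linearly dependent. Lemma \ref{lem:simons} now gives $\lie{so}(E)\subseteq\lie k$.

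Enlarge $E$ to a maximal subspace with $\lie{so}(E)\subseteq\lie k$. Since $\dim E\geq3$, the $\lie{so}(E)$-module $E$ is absolutely irreducible. Thus
\[\lie k=\lie{so}(E)\oplus(E\wedge E')\oplus(\lie k\cap\lie{so}(E^\perp))\]
for a subspace $E'\subseteq E^\perp$. Maximality forces $E'=0$, so $E$ is $\lie k$-invariant and $E=\lie p$. Then $\lie k=\lie{so}(\lie p)$ and the rank is one, a contradiction.
\end{proof}

Let $\Cas=-\sum A_j^2$ be the Casimir operator of $\lie k$, for a basis $\{A_j\}$ that is orthonormal for $\lr{\,,}$. It acts as $\frac12$ on $\lie p$. The homology of $\lie n$ is a $\lie k$-module, graded by the degree $d$ in $s$. We use Garland's formula for the Laplacian of $\lie n$ (\cite{garland,gl}; see \cite[Proposition 3.1]{mfp} for this setting) in the following form:
\begin{equation}\label{eq:garland}
\Cas\ \text{ acts on }\ H_j(\lie n)_d\ \text{ as the scalar }\ d/2.
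\end{equation}
The case $d=3$ of the next proposition is equivalent to a case by case computation of Galaev \cite{galaev}.

\begin{prop}\label{prop:H2}
$H_2(\lie n)_d=0$ for all $d\geq3$.
\end{prop}
\begin{proof}
The degree $d$ part of $\Lambda^2\lie n$ embeds in a sum of copies of $\lie p\otimes\lie k$ when $d$ is odd, and of $\lie p\otimes\lie p$ and $\lie k\otimes\lie k$ when $d$ is even. By \eqref{eq:garland}, it suffices to show that $\Cas<\frac32$ on the first module and $\Cas<2$ on the other two. Recall that, on the tensor product of irreducible modules with highest weights $\lambda$ and $\lambda'$,
\[\Cas\leq\Cas(\lambda)+\Cas(\lambda')+2(\lambda,\lambda').\]

Let $\theta$ be the highest root of a simple ideal of $\lie k$. Then $\Cas(\theta)$ is the ratio of the Killing forms of $\lie k$ and $\lie g$ on that ideal. Their difference is the trace form of $\lie p$, so Lemma \ref{lem:index} gives
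\[\Cas(\theta)=1-\tfrac14|\theta|^2\sum n_\mu^2<1-n|\theta|^2.\]
If $\lambda$ is a highest weight of $\lie p^\C$, then $2(\lambda,\theta)\leq n|\theta|^2$. The center of $\lie k$ is a trivial module. Thus $\Cas<\frac32$ on $\lie p\otimes\lie k$. Since $\Cas(\theta)+|\theta|^2<1$ and roots of different ideals are orthogonal, $\Cas<2$ on $\lie k\otimes\lie k$.

Finally, $|\lambda|^2\leq\Cas(\lambda)=\frac12$, with equality only for a one-dimensional module. That would give $\dim\lie p\leq2$, which is impossible. Hence $\Cas<2$ on $\lie p\otimes\lie p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pres}]
Let $\lie f$ be the free Lie algebra on $\lie p$, and let $\lie r$ be the kernel of the graded surjection $\lie f\to\lie n$, $X\mapsto sX$. Hopf's formula gives $H_2(\lie n)=\lie r/[\lie f,\lie r]$. By Proposition \ref{prop:H2}, the ideal $\lie r$ is generated by its part of degree two. By Lemma \ref{lem:simons}, this part is spanned by commuting pairs. So $(b)$ provides a homomorphism $\Phi\co\lie n\to\lie L$ with $\Phi(sX)=\varphi(X)$.

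For $A\in\lie k$, the identity $\Phi([A,U])=[\varphi(A),\Phi(U)]$ holds on the generators of $\lie n$ by $(a)$. By the Jacobi identity it holds on $\lie n$. Therefore $\Phi$ extends to $\lie P$. Uniqueness is clear.
\end{proof}

\subsection{Subalgebras of finite codimension}\label{sec:ideals}

We return to an arbitrary higher rank pair.

\begin{lem}\label{lem:codim}
A subalgebra $\lie q\subseteq\lie P$ of finite codimension $N$ contains $f\lie P$ for a nonzero $f\in\mathcal R$ of degree at most $N^2+N+1$ in $s^2$.
\end{lem}
\begin{proof}
Let $\lie q_1$ be the kernel of the representation of $\lie q$ on $\lie P/\lie q$. It has codimension at most $N^2+N$ in $\lie P$. So the module $\lie P/\mathcal R\lie q_1$ is annihilated by a nonzero $h\in\mathcal R$ of degree at most $N^2+N$. Since the bracket is $\mathcal R$-bilinear,
\[\lie q\supseteq[\lie q_1,\lie P]=[\mathcal R\lie q_1,\lie P]\supseteq h[\lie P,\lie P]\supseteq s^2h\lie P.\qedhere\]
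\end{proof}

\section{An Ambrose--Singer theorem over bases of higher rank}\label{sec:AS}

We keep the notation of section \ref{sec:prelim}. For $y\in\tM$, the elements $U\in\lie P$ with $\Phi(U)(y)=0$ form a subalgebra of codimension at most $\dim\tM$. By Lemma \ref{lem:codim},
\[J_y=\{h\in\mathcal R~|~\Phi(hU)(y)=0\text{ for all }U\in\lie P\}\]
is a nonzero ideal of $\mathcal R$, and the degree of its monic generator is bounded independently of $y$. We prove Theorem \ref{thm:finite} by showing that $J_y$ is constant on a dense set. Since $\lie P$ has infinite dimension and the fields are only smooth, some care is needed even along a flow line.

\begin{lem}\label{lem:const}
Let $Z$ be a vector field on an open subset of $\tM$. Suppose that there is an $\mathcal R$-linear map $\delta\co\lie P\to\lie P$ with $[Z,\Phi(U)]=\Phi(\delta U)$ for all $U$. Then $J_y$ is constant along the integral curves of $Z$.
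\end{lem}
\begin{proof}
Let $\psi_t$ be the local flow of $Z$ and $y(t)=\psi_t(y)$. Define
\[e_t\co\lie P\to T_y\tM,\qquad e_t(U)=d\psi_{-t}\big(\Phi(U)(y(t))\big).\]
Then $\dot e_t=e_t\circ\delta$, and $J_{y(t)}$ consists of the $h$ with $e_t\circ h=0$. Let $f_t$ be its monic generator. Choose $t_0$ where the degree $d$ of $f_t$ in $s^2$ is maximal.

The maps $e_{t_0}\circ s^{2j}$, $0\leq j<d$, are linearly independent. They remain so on a suitable finite dimensional subspace of $\lie P$, and hence for $t$ near $t_0$. For such $t$ the degree of $f_t$ is $d$. Its coefficients solve an injective linear system, so they are smooth in $t$. Differentiating $e_t\circ f_t=0$, we get
\[0=e_t\circ\dot f_t+e_t\circ f_t\circ\delta=e_t\circ\dot f_t.\]
Since $\dot f_t$ has degree less than $d$, it vanishes. So $f_t$ is constant near every time at which its degree is maximal.

Let $I\ni t_0$ be the maximal open interval on which $f_t=f_{t_0}$. On the closure of $I$, the map $e_t$ factors through the finite dimensional space $\lie P/f_{t_0}\lie P$. There it equals $e_{t_0}\circ\exp((t-t_0)\delta)$. This exponential is invertible and $\mathcal R$-linear, so $f_t=f_{t_0}$ on the closure of $I$. The previous paragraph then shows that $I$ has no endpoint in the domain of the curve.
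\end{proof}

Let $M_0\subseteq M$ be the union of the dual leaves of maximal dimension. By Theorem \ref{thm:wilking}, it is the regular set of a singular Riemannian foliation. Hence it is open, dense and connected \cite{molino}.

\begin{lem}\label{lem:normal}
Let $\nu$ be a local vector field on $M_0$ that is normal to the dual leaves and projectable to their local leaf space. Then $(\nu,0)$ is tangent to $\tM$ and commutes with $\Phi(\lie P)$.
\end{lem}
\begin{proof}
The dual leaves contain the horizontal directions, so $\nu$ is vertical for $\pi$. Thus $(\nu,0)$ is tangent to $\tM$, and it is $K$-invariant.

The parallel Jacobi fields in Theorem \ref{thm:wilking} are vertical and arise from variations by horizontal geodesics. Such a field is a holonomy field: its difference with the holonomy field of the same initial value vanishes at $t=0$, has horizontal initial derivative, and projects to zero in $B$. So holonomy transformations along geodesics preserve the normal spaces of the dual leaves.

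The flow of $X^*$ acts on the fibers of $\tM\to G$ by these transformations. For small times it does not change the projection of a vector to the local leaf space of the dual foliation. It therefore preserves $(\nu,0)$. The fields $A^*$ and $X^*$ generate $\Phi(\lie P)$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Apply Lemma \ref{lem:const} to $Z=\Phi(W)$ and $\delta=\ad_W$, for $W\in\lie k\oplus s\lie p$. It shows that $J_y$ is constant on the preimage in $\tM$ of each dual leaf. Now apply it to $Z=(\nu,0)$ and $\delta=0$. It follows that $J_y$ is locally constant on the preimage of $M_0$, which is connected and dense. A generator $f$ of this ideal satisfies $\Phi(f\lie P)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lift}}\label{sec:lift}

Form $\tM$ and $\Phi$ for the composition $M\to G/H\to G/K$, and consider
\begin{equation}\label{eq:rho}
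\rho\co\tM\to K/H,\qquad\rho(x,g)=g^{-1}\pi(x).
\end{equation}
The map $\pi$ sends curves that are horizontal over $G/K$ to horizontal curves of $G/H\to G/K$. The metric is adapted, so the horizontal lifts to $G/H$ of $g\exp(tX)K$ are the curves $g\exp(tX)kH$, $k\in K$. Hence $\rho$ is constant along each $X^*$, and $d\rho$ annihilates $\Phi(\lie n)$.

Take $f$ as in Theorem \ref{thm:finite}. After multiplying it by $s^2(s^2-1)$, we can write $f=(s^2-1)^jf_1$, where $j\geq1$ and $f_1$ vanishes at $s=0$ but not at $s=1$. Choose $\epsilon,r\in\mathcal R$ with $r(1)=1$ and
\[\epsilon\equiv0\pmod{f_1},\qquad \epsilon\equiv1\equiv s^2r^2\pmod{(s^2-1)^j}.\]
For $r$ one can take a Taylor polynomial of $(s^2)^{-1/2}$ at $s^2=1$. Define
\[\kappa\co\lie g\to\lie n,\qquad \kappa(A+X)=\epsilon\,(A+rsX).\]
The map $\kappa$ is $K$-equivariant, it is a homomorphism modulo $f\lie P$, and $\kappa(U)(1)=U$.

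Since $\tM$ is compact and $G$ is simply connected, $\Phi\circ\kappa$ integrates to a right action $y\cdot g$ of $G$ on $\tM$. This action covers the right translations of $G$, preserves $\rho$, and satisfies $R_k(y\cdot g)=R_k(y)\cdot k^{-1}gk$.

Let $\tM_1$ be the fiber of $\tM$ over $1\in G$. Every point of $\tM$ is uniquely of the form $y\cdot g$ with $y\in\tM_1$. Define a left action of $G$ by
\[h\star(y\cdot g)=y\cdot hg.\]
We have $R_k(y\cdot g)=y'\cdot gk$, where $y'=R_k(y)\cdot k^{-1}\in\tM_1$ does not depend on $g$. So the left action commutes with $K$ and descends to $M$. It preserves $\rho$ and covers the left translations of $G$. Since $\pi(x)=g\rho(x,g)$, the map $\pi$ is equivariant. Therefore $M\cong G\times_HF$.

Now let $H=K$. The simply connected group $\Lambda$ with Lie algebra $\lie P/f\lie P$ acts on $\tM$, and the kernel of $\Lambda\to G$ preserves $\tM_1\cong F$. A loop at the base point of $B$ lifts to a loop $c$ at $1\in G$, because $K$ is connected. Write $c^{-1}\dot c=A(t)+X(t)$ and solve $\lambda^{-1}\dot\lambda=A(t)+sX(t)$ in $\Lambda$, with $\lambda(0)=1$. The curves $y\cdot\lambda(t)$ project to the horizontal lifts of the loop. So its holonomy is given by the endpoint of $\lambda$, which lies in that kernel. \qed

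\section{Lie groups and multiplication maps}\label{sec:groups}

From now on $G$ is simple and $M$ is a compact connected Lie group with a bi-invariant metric and Lie algebra $\lie m$. Until section \ref{sec:proof}, the base of $\pi$ is $B=G/K$.

Since $G$ is simple and $\dim K>0$, we have $H^3(B;\R)=0$. Invariant forms on a symmetric space are harmonic, so $\lie p$ carries no nonzero $K$-invariant $3$-form.

\subsection{The velocity maps}\label{sec:velocity}

For $X\in\lie p$, write the horizontal lift $\bar X$ in the left and right trivializations:
\[\iota(X),\iota'(X)\co\tM\to\lie m,\qquad \iota(X)=x^{-1}\bar X,\quad\iota'(X)=\bar Xx^{-1}.\]
These maps are linear in $X$. The flow of $X^*$ is
\begin{equation}\label{eq:flow}
\psi_t(x,g)=\big(x\exp(t\,\iota(X)(x,g)),\ g\exp(tX)\big).
\end{equation}

\begin{lem}\label{lem:iota}
We have $\iota(Y)\circ R_k=\iota(\Ad_kY)$. If $X,Y\in\lie p$ commute, then
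\[[\iota(X),\iota(Y)]=0\qquad\text{and}\qquad X^*\iota(Y)=0.\]
The same statements hold for $\iota'$.
\end{lem}
\begin{proof}
The first identity is immediate from the definition. For commuting $X,Y$, the plane spanned by $\bar X,\bar Y$ has zero curvature, so $[\iota(X),\iota(Y)]=0$. The Maurer--Cartan equation and \eqref{eq:flat} then give $X^*\iota(Y)=Y^*\iota(X)$.

Horizontal lifts of geodesics are geodesics, so $X^*\iota(X)=0$ for all $X$. Polarizing, $X^*\iota(Y)=-Y^*\iota(X)$. Hence $X^*\iota(Y)=0$. The statements for $\iota'=\Ad_x\iota$ follow.
\end{proof}

The next lemma is related to Tapp's theorem that holonomy fields in compact Lie groups are bounded \cite{tapp}.

\begin{lem}\label{lem:orbit}
For each $X\in\lie p$, the map $\iota(X)$ takes values in a single adjoint orbit of $M$.
\end{lem}
\begin{proof}
The multiples of the vectors $X\neq0$ with $\exp X=1$ are dense in $\lie p$. By linearity and continuity, it suffices to treat such an $X$.

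Let $Z=\iota(X)(x,g)$. Let $T$ and $T_0$ be the closures of $\exp(\R Z)$ and $\exp(\mathbb ZZ)$, so that $\dim T\leq\dim T_0+1$. By \eqref{eq:flow}, the set $xT_0$ lies in the fiber through $x$. Hence $Z$ is orthogonal to the Lie algebra of $T_0$. So $Z$ is one of the two vectors of length $\|X\|$ that are tangent to $T$ and normal to $T_0$.

Up to conjugation, $M$ contains only countably many nested pairs of tori. Thus $\iota(X)$ meets only countably many adjoint orbits. Since $\tM$ is connected, it meets only one.
\end{proof}

\subsection{Reduction to a single dual leaf}\label{sec:reduction}

By Lemma \ref{lem:orbit}, the component of $\iota(X)$ in the center of $\lie m$ is constant on $\tM$. By Lemma \ref{lem:iota}, it is then a $K$-invariant linear function of $X\in\lie p$, so it vanishes. The central directions of $M$ are therefore vertical.

Pass to a finite cover that is the product of a simply connected group and a torus. The fibers remain connected because $B$ is simply connected. By Theorem \ref{thm:lytchak}, the cover is a product of Lie groups $M_1\times M'$, the submersion depends only on the first coordinate, and the dual leaves are the slices $M_1\times\{z\}$.

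We replace $M$ by $M_1$. Thus, until section \ref{sec:proof}, \emph{$M$ is simply connected and is a single dual leaf}. We denote its simple factors by $M_e$. After a translation, we also assume that $\pi(1)=K$.

\subsection{Compactness of the holonomy}\label{sec:compact}

\begin{prop}\label{prop:compact}
There are distinct positive numbers $s_1=1,s_2,\dots,s_m$ and a transitive right action of $L=K\times G^m$ on $\tM$ with the following properties. The diagonal copy of $K$ acts by the maps $R_k$, and $X^*$ is the action field of $(0,s_1X,\dots,s_mX)$ for every $X\in\lie p$.
\end{prop}
\begin{proof}
By Lemma \ref{lem:orbit}, we can write locally $\iota(X)=\Ad_uZ_0$, with $u$ smooth and $Z_0$ constant. The first component of \eqref{eq:flow} is then $xu\exp(tZ_0)u^{-1}$. So $d\psi_t$ is bounded uniformly in $t$. It follows that $\ad_{X^*}$ generates a bounded one-parameter group on the finite dimensional space $\Phi(\lie P)$. Thus it is semisimple, with imaginary eigenvalues.

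Take $f$ as in Theorem \ref{thm:finite} and complexify. The algebra $(\lie P/f\lie P)^\C$ is a direct sum of ideals, one for each root of $f$ as a polynomial in $s^2$. By the previous paragraph, $\Phi$ annihilates the image of the nilpotent part of $\ad_{sX}$. It also annihilates the generalized eigenspaces of $\ad_{sX}$ whose eigenvalue is not imaginary.

For a root $z^2\neq0$ of multiplicity $j$, the ideal is $\lie g^\C\otimes\C[s]/(s-z)^j$. On it, $\ad_{sX}$ has semisimple part $z\ad_X$ and nilpotent part $(s-z)\ad_X$. Since $[\lie p,\lie g]=\lie g$, the map $\Phi$ annihilates all multiples of $s-z$ in this ideal. If $z$ is not real, the nonzero eigenvalues of $z\ad_X$ are not imaginary, so $\Phi$ annihilates the whole ideal.

On the ideal of the root $0$, the operator $\ad_{sX}$ is nilpotent. As $[s\lie p,\lie P]=\lie n$, the restriction of $\Phi$ to this ideal factors through evaluation at $0$.

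Therefore $\Phi$ factors through a surjection
\[\lie P\to\lie k\oplus\lie g^m,\qquad U\mapsto(U(0),U(s_1),\dots,U(s_m)),\]
with distinct $s_a>0$, among which we include $s_1=1$. The action of $\lie g^m$ integrates to an action of $G^m$, which the maps $R_k$ normalize by conjugation. Since $L$ is the semidirect product of the diagonal $K$ and $G^m$, we obtain an action of $L$. It is transitive because there is only one dual leaf.
\end{proof}

Write $L=L_0\times\dots\times L_m$, with $L_0=K$, and $l=(l_0,\dots,l_m)$. Let $x(l)$ be the $M$-component of $(1,1)\cdot l\in\tM$. Its $G$-component is $l_1$. Then $x\co L\to M$ is a surjective submersion, and
\begin{equation}\label{eq:x}
x(1)=1,\qquad x(lk)=x(l)\ \text{ for $k$ in the diagonal }K,\qquad \pi(x(l))=l_1K.
\end{equation}
We regard $\iota(X)$ and $\iota'(X)$ as functions on $L$, and $A^*,X^*$ as left invariant fields on $L$. These fields generate the Lie algebra of $L$.

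\subsection{Separation of variables}\label{sec:separation}

Fix a maximal abelian subspace $\lie a\subseteq\lie p$. For a restricted root $\beta$, let $\lie g_\beta\subseteq\lie g^\C$ be the space on which $\ad_Y=i\beta(Y)$ for all $Y\in\lie a$. Let $\lie k_\beta=\{E+\sigma E~|~E\in\lie g_\beta\}$. Denote by $\lie l_a^\beta$ the copy of $\lie g_\beta$ in the $a$-th factor if $a\geq1$, and the copy of $\lie k_\beta$ if $a=0$. We view its elements as complex left invariant fields on $L$.

\begin{lem}\label{lem:generate}
Fix $a$ and a root $\beta$. The spaces $\lie l_a^\gamma$, with $\gamma$ not proportional to $\beta$, generate the complexified Lie algebra of $L_a$.
\end{lem}
\begin{proof}
The sum of these spaces is normalized by the centralizer of $\lie a$, and by the spaces of the roots proportional to $\beta$. So the subalgebra $\lie q$ that they generate is an ideal. It is nonzero since $\dim\lie a\geq2$. For $a\geq1$ we are done, because $G$ is simple.

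For $a=0$, the ideal $\lie q$ is invariant under conjugation. Its orthogonal complement in $\lie k$ is an ideal that centralizes $\ker\beta\neq0$. The subspace of $\lie p$ annihilated by this ideal is $K$-invariant, hence equal to $\lie p$. So the complement is zero.
\end{proof}

\begin{lem}\label{lem:wall}
If $E\in\lie l_a^\beta$, there is a function $u_E\co L\to\lie m^\C$ with $E\iota(Y)=\beta(Y)u_E$ for all $Y\in\lie a$.
\end{lem}
\begin{proof}
We must show that $E\iota(Y)=0$ when $\beta(Y)=0$. Let $W\in\lie g_\beta$ and $A=W+\sigma W$. Then $[A,Y]=0$, so $A^*\iota(Y)=0$ by Lemma \ref{lem:iota}. With a superscript indicating the factor, this reads
\[A^{(0)}\iota(Y)+\sum_{a\geq1}\Big(W^{(a)}\iota(Y)+(\sigma W)^{(a)}\iota(Y)\Big)=0.\]
For $X\in\lie a$ we have $X^*\iota(Y)=0$. Hence the terms above are eigenfunctions of $X^*$, with eigenvalues $0$ and $\pm is_a\beta(X)$. These are distinct when $\beta(X)\neq0$, so each term vanishes.
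\end{proof}

\begin{prop}\label{prop:one}
For each simple factor $M_e$, there is an index $a=a(e)$ such that the $M_e$-component $\iota_e(Y)$ of $\iota(Y)$ depends only on $l_a$, for all $Y\in\lie p$. Likewise, there is an index $b=b(e)$ such that $\iota'_e(Y)$ depends only on $l_b$.
\end{prop}
\begin{proof}
We treat $\iota$; the proof for $\iota'$ is the same. Let $a\neq a'$, and take $E\in\lie l_a^\beta$ and $E'\in\lie l_{a'}^\gamma$ with $\beta,\gamma$ not proportional. The fields $E$ and $E'$ commute. By Lemma \ref{lem:wall}, the linear map $Y\mapsto EE'\iota(Y)$ vanishes on $\ker\beta$ and on $\ker\gamma$, hence on $\lie a$.

By Lemma \ref{lem:generate}, $E\iota(Y)$ does not depend on $l_{a'}$. This holds for all $\beta$, so a second application of that lemma shows that all mixed derivatives of $\iota(Y)$ in $l_a$ and $l_{a'}$ vanish. The mean of $\iota(Y)$ over $L$ is a $K$-invariant linear function of $Y\in\lie p$, so it is zero. Therefore
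\begin{equation}\label{eq:sum}
\iota(Y)(l)=\sum_{a=0}^m\iota^a(Y)(l_a),\qquad Y\in\lie a,
\end{equation}
where each $\iota^a(Y)$ has mean zero. Let $\lie m^a\subseteq\lie m$ be the subalgebra generated by all values of the functions $\iota^a(Y)$, $Y\in\lie a$.

\begin{claim}
$[\lie m^a,\lie m^{a'}]=0$ if $a\neq a'$.
\end{claim}
\begin{proof}
Take $E,E'$ as above and $Y,Y'\in\lie a$. Applying $EE'$ to the identity $[\iota(Y),\iota(Y')]=0$, we get
\[\big(\beta(Y)\gamma(Y')-\gamma(Y)\beta(Y')\big)[u_E,u_{E'}]=0.\]
So $[u_E,u_{E'}]=0$. Thus $[E\iota^a(Y),\iota^{a'}(Y')]$ is annihilated by all such $E'$. By Lemma \ref{lem:generate}, it is constant in $l_{a'}$. It has mean zero in $l_{a'}$, so it vanishes.

Then $[\iota^a(Y),\iota^{a'}(Y')]$ is annihilated by every $E$ in every $\lie l_a^\beta$. It is constant in $l_a$ and has mean zero, so it vanishes as well.
\end{proof}

Every $Y\in\lie p$ is $K$-conjugate to a vector of $\lie a$. By Lemma \ref{lem:iota}, a decomposition \eqref{eq:sum} therefore holds for all $Y\in\lie p$, with $\iota^a(Y)$ taking values in $\lie m^a$. So $x^{-1}dx$ sends the generating fields $A^*,X^*$ into the subalgebra $\sum\lie m^a$. It follows that $x(L)$ lies in the corresponding connected subgroup.

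Since $x$ is onto, $\sum\lie m^a=\lie m$. The $\lie m^a$ are thus commuting ideals of a semisimple algebra, and each simple ideal lies in exactly one of them.
\end{proof}

\subsection{The simple factors}\label{sec:factors}

Let $x_e\co L\to M_e$ be the components of $x$.

\begin{prop}\label{prop:edge}
For each $e$, the indices $a=a(e)$ and $b=b(e)$ are distinct, and
\begin{equation}\label{eq:edge}
x_e(l)=v_e(l_b)\,u_e(l_a)^{-1}
\end{equation}
for homomorphisms $u_e\co L_a\to M_e$ and $v_e\co L_b\to M_e$ that agree on $K$. Moreover, $u_e$ is an isomorphism if $a\neq0$, and $v_e$ is an isomorphism if $b\neq0$.
\end{prop}
\begin{proof}
Let $h\in L$ satisfy $h_a=1$. The maps $x_e(l)$ and $x_e(hl)$ have the same left trivialized derivatives along the fields $A^*$ and $X^*$. Since these fields generate, $x_e(hl)=v(h)x_e(l)$ for some $v(h)\in M_e$. In the same way, $x_e(hl)=x_e(l)u(h)^{-1}$ when $h_b=1$. Both $u$ and $v$ are continuous homomorphisms.

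If $h_a=h_b=1$, then $v(h)$ is central, because $x_e$ is onto. By connectedness, $v(h)=1$. So $x_e$ depends only on $l_a$ and $l_b$.

Suppose that $a=b$. If $a=0$, then $x_e$ is constant by \eqref{eq:x}, which is absurd. If $a\geq1$, then $x_e$ descends to a submersion $G/K\to M_e$, whose differential is given by $\iota_e/s_a$. By Lemmas \ref{lem:iota} and \ref{lem:orbit}, the norm of $\iota_e(X)$ is constant on $L$ and $K$-invariant in $X$. It is therefore a constant multiple of $\|X\|$. So $G/K\to M_e$ is a covering, hence a diffeomorphism. This contradicts $H^3(B;\R)=0$.

Thus $a\neq b$ and \eqref{eq:edge} holds. By \eqref{eq:x}, the maps $u=u_e$ and $v=v_e$ agree on $K$. A surjective homomorphism $G\to M_e$ is an isomorphism, as both groups are simple and simply connected. If $a=0$, then $x_e(l)=v(l_bl_0^{-1})$, so $v$ is onto. The case $b=0$ is symmetric.

It remains to consider $a,b\geq1$. Since $x_e$ is a submersion, the Lie algebra of $M_e$ equals $u(\lie g)+v(\lie p)$. For $X\in\lie p$, the curve $\exp(ts_bv(X))\exp(-ts_au(X))$ is a component of a horizontal geodesic through $1$. So it is a one-parameter subgroup, which forces $[u(X),v(X)]=0$.

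Let $V$ be the orthogonal complement of $u(\lie g)$ in the Lie algebra of $M_e$. Let $w\co\lie p\to V$ be the composition of $v$ with the orthogonal projection. It is onto and $K$-equivariant, and $[u(X),w(X)]=0$. Hence
\[(X,Y,Z)\mapsto\lr{[u(X),w(Y)],w(Z)}\]
is a $K$-invariant $3$-form on $\lie p$, so it vanishes. Then $u(\lie p)$ acts trivially on $V$, and therefore so does $u(\lie g)$. But $V$ is a quotient of the non-trivial irreducible $K$-module $\lie p$. So $V=0$ and $u$ is onto. The same argument applies to $v$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We begin with the case $H=K$, keeping the reduction of section \ref{sec:reduction}. Consider the graph with vertices $0,\dots,m$ and one edge $e$ joining $a(e)$ to $b(e)$ for each simple factor $M_e$.

\begin{claim}
The vertices $0$ and $1$ lie in the same connected component.
\end{claim}
\begin{proof}
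Suppose that the component $C$ of $1$ does not contain $0$. Say that it has $p$ vertices and $q$ edges. The maps \eqref{eq:edge} for the edges of $C$ define a smooth surjection $G^p\to\prod_{e\in C}M_e\cong G^q$. It is invariant under the free right action of the diagonal $K$. So $q\dim G\leq p\dim G-\dim K$. Thus $q<p$, and $C$ is a tree.

Given $g\in G$, we can then choose $l\in L$ with $l_1=g$, with $u_e(l_{a(e)})=v_e(l_{b(e)})$ for all edges of $C$, and with $l_a=1$ outside $C$. We obtain $x(l)=1$. By \eqref{eq:x}, $gK=\pi(x(l))=K$ for every $g$, which is absurd.
\end{proof}

Choose a path $1=a_0,a_1,\dots,a_n=0$ with distinct vertices, and number its edges from $1$ to $n$. Inversion is an isometry of $M_e$ and interchanges the roles of $u_e$ and $v_e$. So we may assume that
\[x_j(l)=v_j(l_{a_{j-1}})\,u_j(l_{a_j})^{-1},\qquad j=1,\dots,n.\]
Identify these factors of $M$ with $G$, one after the other, in such a way that $v_1=\mathrm{id}$ and $v_{j+1}=u_j$. Since $u_j=v_j$ on $K$, all these maps restrict to the identity on $K$. The product telescopes:
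\[x_1(l)\cdots x_n(l)=l_1l_0^{-1}\in l_1K.\]
Since $x$ is onto, \eqref{eq:x} gives $\pi=x_1\cdots x_nK$ on all of $M$. Any further simple factor would be vertical, and this is impossible because $M$ is a single dual leaf.

Now let $H\subseteq K$ and $\pi\co M\to G/H$ be arbitrary, and let $Q$ be the bi-invariant metric that defines the normal metric. Apply the above to the composition $M\to G/H\to G/K$. A finite cover of $M$ is then $G^n\times M'$. The composition is $(x,z)\mapsto\mu(x)K$, where $\mu(x)=x_1\cdots x_n$, and its dual leaves are the slices $G^n\times\{z\}$.

The map $\mu\co G^n\to G$ is a Riemannian submersion for exactly one bi-invariant metric on $G$. Comparing on $G/K$, we see that this metric is $Q$. So $\mu$ sends curves that are horizontal over $G/K$ to curves whose left trivialized velocity lies in $\lie p$. The map \eqref{eq:rho} is constant along the fields $X^*$. Hence $\mu(x)^{-1}\pi(x,z)\in K/H$ is constant on the dual leaves. That is,
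\[\pi(x,z)=\mu(x)\rho_0(z)\qquad\text{for a smooth map }\rho_0\co M'\to K/H.\]

For fixed $z$, the map $x\mapsto\mu(x)\rho_0(z)$ is already a Riemannian submersion onto $G/H$. So, for a covector $\alpha$ on $G/H$, the $G^n$-component of $\pi^*\alpha$ has norm $\|\alpha\|$. Since $\|\pi^*\alpha\|=\|\alpha\|$, the $M'$-component vanishes. Thus $\rho_0$ is a constant $kH$. A right translation by $k$ in the last copy of $G$ turns $\pi$ into $(x,z)\mapsto x_1\cdots x_nH$.

On the cover, the fibers are the orbits of $G^{n-1}\times H\times M'$ acting by left and right translations. Our identifications were composed of translations, isomorphisms and inversions of factors. So the action is by left and right translations in the original group structure too, and it descends to $M$. \qed

\begin{proof}[Proof of Corollary \ref{cor:product}]
Write $\pi=(\pi_1,\pi_2)$ and apply Theorem \ref{thm:main} to $\pi_1$. We obtain a cover $G^n\times M'$ on which $\pi_1$ is a multiplication map.

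A plane spanned by a vector tangent to $G/H$ and a vector tangent to $B'$ has zero curvature. By O'Neill's formula, so does its horizontal lift. Thus, in the left trivialization, every $\pi_2$-horizontal vector commutes with every $\pi_1$-horizontal vector. In each copy of $G$, the components of the $\pi_1$-horizontal vectors contain a conjugate of $\lie p$, which generates $\lie g$.

So the $\pi_2$-horizontal vectors are tangent to $M'$, and $\pi_2$ factors through a Riemannian submersion $M'\to B'$. The last statement follows by induction on the number of irreducible factors of the base.
\end{proof}

\end{document}
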